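\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\SN}{\mathcal{S}_N}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{SPECTRAL GAP FOR THE KAC MODEL WITH LONG-RANGE FORCES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kac conjecture holds for the repulsive potential $\rho^{-p}$ exactly when $p\geq 2$. We find the order of the gap for a general collision law, and its exact asymptotics for Coulomb forces.
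\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 82C40, 60K35, 35Q20}
\leftline{\footnotesize\qquad Key Words: spectral gap, soft potentials, Landau equation}

\section{Introduction}

The force between the molecules of a dilute gas enters kinetic theory through the collision kernel. For hard spheres, the faster a molecule moves, the more often it collides. For forces that decay slowly with distance the situation is reversed: a fast molecule is rarely deflected by much, and it feels the gas mainly through grazing encounters. One would like to know whether these encounters bring a gas of $N$ molecules to equilibrium at a rate that does not deteriorate as $N$ grows.

Kac \cite{K56,K59} modeled the gas by a reversible Markov process of random binary collisions, and conjectured that its spectral gap stays away from zero as $N\to\infty$. For one-dimensional velocities and constant collision rates this was proved by Janvresse \cite{J01}, and the gap was computed in \cite{CCL03,Mas}. Maxwellian molecules in three dimensions were treated in \cite{CCL03,CGL,Cap}. Carlen, Carvalho and Loss \cite{CCL14} then found a way to carry velocity-dependent rates through an induction on $N$. They later used it in three dimensions for the rates $|v_i-v_j|^\gamma$ with $0\le\gamma\le2$, which include hard spheres \cite{CCL20}. Sasada \cite{Sas} obtained related results for energy exchange models.

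For the potential $\rho^{-p}$, $p>1$, a pair with relative speed $r$ is deflected through a small angle $\theta$ at a rate of order
\[
r^\gamma\,\theta^{-1-2s}\dd\theta\ ,\qquad \gamma=1-\frac4p\ ,\quad s=\frac1p\ .
\]
The results above thus reach down to $p=4$. To our knowledge, no gap uniform in $N$ was known for any kernel with $\gamma<0$. Recent work on these particle systems, such as \cite{FM,FW}, concerns propagation of chaos. For Coulomb forces the process is a diffusion, due to Balescu and Prigogine, which underlies the Landau equation. Kiessling and Lancellotti \cite{KL} studied it and reported that its gap vanishes as $N\to\infty$.

Much more is known about the linearized kinetic equations. With an angular cutoff there is no gap when $\gamma<0$ \cite{Caf}. Without cutoff there is a gap exactly when $\gamma+2s\ge0$ \cite{MS,GS,AMUXY}, and the same holds for the Landau equation with $s=1$ \cite{DL,MS}. These results do not give lower bounds for the particle system. Its trial functions can be concentrated on configurations far from any Maxwellian, for instance those in which one particle has most of the energy.

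We settle the Kac conjecture for all of these forces, and for a general class of collision laws with no scaling property. The answer depends on a single quantity, the rate at which a fast particle gives unit kicks to the others. We first describe the process and state the results.

\subsection{The Kac process with a general collision law}

Let $\SN$ be the sphere of all $v=(v_1,\dots,v_N)\in(\R^3)^N$ with
\[
\sum_k v_k=0\ ,\qquad \sum_k x_k=N\ ,\qquad\text{where } x_k:=|v_k|^2\ .
\]
Let $\sigma$ be its uniform probability measure. Integrals, norms and variances refer to $\sigma$ unless we say otherwise. For a pair $i\ne j$ write
\[
v_i=z+\frac r2\,\omega\ ,\qquad v_j=z-\frac r2\,\omega\ ,\qquad r\ge0\ ,\quad \omega\in S^2\ .
\]
Given $z$, $r$ and the other velocities, $\omega$ is uniform on $S^2$. A collision replaces $\omega$ by some $\omega'$ and changes nothing else. We call the new configuration $v'$. If the angle between $\omega$ and $\omega'$ is $\theta$, then
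\[
|v_i'-v_i|=|v_j'-v_j|=r\sin(\theta/2)\ .
\]
Let $\langle\cdot\rangle_\theta$ be the uniform average over all $\omega'$ at angle $\theta$ from $\omega$. If $\theta$ is a function of $r$, the resulting joint law of $(v,v')$ is symmetric. We refer to this as reversibility.

A \emph{collision law} consists of a function $\Psi(r)\geq0$ and a family of measures $\beta_r$ on $(0,\pi]$, both measurable in $r$. The measures describe jumps, as in the Boltzmann equation, and $\Psi$ describes diffusion, as in the Landau equation. The Dirichlet form of the Kac process is
\begin{align}
\E_N(f)&=\frac2{N-1}\sum_{i<j}\D_{ij}(f)\ ,\label{form}\\
\D_{ij}(f)&=\int\Big[\Psi(r)|\nabla_\omega f|^2+\frac12\int\big\langle (f(v')-f(v))^2\big\rangle_\theta\,\beta_r({\rm d}\theta)\Big]\dd\sigma\ .\label{pair}
\end{align}
The \emph{spectral gap} $\Delta_N$ is the infimum of $\E_N(f)/\Var f$ over non-constant Lipschitz functions. Restricting to functions that are symmetric in the particles defines $\Delta_N^{\rm sym}\geq\Delta_N$. The Kac conjecture is the statement $\inf_N\Delta_N>0$.

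Define the \emph{transfer rate} and its running infimum by
\begin{equation}\label{nu}
\nu(r)=r^2\Psi(r)+\int\min\{1,r^2\sin^2\theta\}\,\beta_r({\rm d}\theta)\ ,\qquad \nu_*(R)=\inf_{1\le r\le R}\nu(r)\ .
\end{equation}
We assume that for some $A\ge1$,
\begin{equation}\label{hyp}
\begin{aligned}
A^{-1}r^4\le\nu(r)&\le Ar^{-2}&&\text{for } 0<r\le1\ ,\\
\nu(r)&\le A\,\nu(\tilde r)&&\text{for } r,\tilde r\ge1 \text{ with } 1/2\le r/\tilde r\le 2\ .
\end{aligned}
\end{equation}
Nothing else is required of the angular dependence.

\begin{thm}\label{main}
Assume \eqref{hyp}. There are constants $c,C>0$ depending only on $A$ such that for all $N\ge2$,
\[
c\,\nu_*(\sqrt N)\ \le\ \Delta_N\ \le\ \Delta_N^{\rm sym}\ \le\ C\,\nu_*(\sqrt N)\ .
\]
In particular, the Kac conjecture holds if and only if $\liminf_{r\to\infty}\nu(r)>0$.
\end{thm}

\begin{cl}\label{power}
Let $-3\le\gamma\le2$, and consider any of the following laws.
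\begin{enumerate}
\item $\Psi=0$ and $\beta_r=r^\gamma b(\theta)\dd\theta$ with $0<\int b<\infty$. Put $s=0$.
\item $\Psi=0$ and $\beta_r=r^\gamma b(\theta)\dd\theta$, where $b$ is integrable away from $0$ and $b(\theta)\asymp\theta^{-1-2s}$ near $0$, with $0<s<1$.
\item $\beta_r=0$ and $\Psi$ is a positive multiple of $r^\gamma$. Put $s=1$.
\end{enumerate}
Then
\[
\Delta_N\asymp\Delta_N^{\rm sym}\asymp N^{\min\{0,\ \gamma/2+s\}}\ .
\]
For the potential $\rho^{-p}$, the gap is of order $1$ when $p\ge2$, and of order $N^{1/2-1/p}$ when $1<p<2$.
\end{cl}

\begin{proof}
In each case $\nu(r)\asymp r^{\gamma+2}$ for $r\le1$ and $\nu(r)\asymp r^{\gamma+2s}$ for $r\ge1$.
\end{proof}

Theorem~\ref{main} also applies to laws with an intrinsic velocity scale. An example is screened Coulomb scattering in the Born approximation,
\[
\beta_r=r\,\big(1+r^2\sin^2(\theta/2)\big)^{-2}\sin\theta\dd\theta\ .
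\]
Here $\nu(r)\asymp\min\{r^3,r^{-1}\}$, so $\Delta_N\asymp N^{-1/2}$.

The Balescu--Prigogine diffusion is the case $\beta_r=0$, $\Psi=2r^{-3}$. With $\Pi$ the projection onto $\omega^\perp$, its form is
\begin{equation}\label{BP}
\E_N(f)=\frac1{N-1}\sum_{i<j}\int\frac{|\Pi(\nabla_i-\nabla_j)f|^2}{|v_i-v_j|}\dd\sigma\ .
\end{equation}
In this case we can compute the constant and identify the slowest mode. It is a single runaway particle that carries one third of the energy.

\begin{thm}\label{coulomb}
For the form \eqref{BP},
\[
\lim_{N\to\infty}\sqrt N\,\Delta_N=\lim_{N\to\infty}\sqrt N\,\Delta_N^{\rm sym}=\frac{9\sqrt3}{4}\ .
\]
Moreover, let $f_N$ be Lipschitz with mean zero and norm one, and suppose that $\sqrt N\,\E_N(f_N)\to9\sqrt3/4$. Then under $f_N^2\dd\sigma$, the largest of the numbers $x_k/N$ tends to $1/3$ in probability, and the second largest tends to $0$.
\end{thm}

\subsection{Application to the Boltzmann and Landau equations}

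Let $M$ be the centered Maxwellian with $\int|v|^2M\dd v=1$. For a function $\varphi$ on $\R^3$, let $\mathcal L(\varphi)$ be the expression \eqref{pair} for $f=\varphi(v_1)+\varphi(v_2)$ and the pair $(1,2)$, with $M\otimes M$ in place of $\sigma$. This is the quadratic form of the linearized collision operator. It vanishes on the span $\mathcal I$ of $1$, $|v|^2$ and the components of $v$. Its gap $\Lambda$ is the infimum of
\[
\mathcal L(\varphi)\big/\operatorname{dist}_{L^2(M)}(\varphi,\mathcal I)^2
\]
over Lipschitz $\varphi\notin\mathcal I$.

\begin{thm}\label{lin}
Assume \eqref{hyp}. With constants depending only on $A$,
\[
c\inf_{r\ge1}\nu(r)\le\Lambda\le C\inf_{r\ge1}\nu(r)\ .
\]
Hence the Kac conjecture holds for a collision law if and only if its linearized collision operator has a gap.
\end{thm}

For power laws, the criterion for $\Lambda>0$ is the known one recalled above. Here it is deduced from the particle system, as Kac had intended.

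Our lower bounds rest on the main idea of \cite{CCL14}. If one velocity is frozen, the others form a Kac system at a slightly different energy. The change of energy appears as a weight in a recursion for the gap, and the recursion has a summable error provided the trial function does not favor configurations with very fast particles. In \cite{CCL14} the weight comes from exact scaling, and the proviso is checked by decomposing the trial function.

Neither step is available here, and Theorem~\ref{coulomb} shows that the proviso can fail. We therefore compare every collision law with one reference walk, whose kicks have size at most one. We run the induction for this walk at all energies simultaneously. The proviso is obtained from the eigenvalue equation, by an estimate of the kind that Agmon \cite{Ag} used for bound states. Our constants are not explicit, apart from the one in Theorem~\ref{coulomb}.

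Section~\ref{sec:ind} introduces the reference walk and the recursion. Section~\ref{sec:low} proves the lower bound in Theorem~\ref{main}. Section~\ref{sec:up} proves the upper bound and Theorem~\ref{lin}, and Section~\ref{sec:cou} treats Coulomb forces. The facts about spheres that we use, including three results quoted from \cite{CGL,CCL20}, are collected in Section~\ref{sec:sph}. Throughout, $c$ and $C$ are positive constants that do not depend on $N$ or on the energy $E$ introduced below.

\section{The induction}\label{sec:ind}

\subsection{Reduction to a reference walk}

Fix a pair, and expand $f=\sum_\ell f_\ell$ in spherical harmonics of $\omega$. Let $\mathsf P_\ell$ be the Legendre polynomials. By the Funk--Hecke formula,
\begin{align*}
\D_{ij}(f)&=\sum_{\ell\ge1}\int a_\ell(r)f_\ell^2\dd\sigma\ ,\\
a_\ell(r)&=\ell(\ell+1)\Psi(r)+\int\big(1-\mathsf P_\ell(\cos\theta)\big)\,\beta_r({\rm d}\theta)\ .
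\end{align*}
Two collision laws can therefore be compared through their \emph{multipliers} $a_\ell(r)$. Lemma~\ref{legendre} shows that for $\ell\ge1$,
\begin{equation}\label{leg}
c\min\{1,\ell^2\sin^2\theta\}\le1-\mathsf P_\ell(\cos\theta)\le2\min\{1,\ell^2\sin^2(\theta/2)\}\ .
\end{equation}

\begin{defi}
In the \emph{reference law}, $\Psi=0$ and $\beta_r$ is a mass $\min\{1,r^2\}$ at the angle $\theta$ with $\sin(\theta/2)=\min\{1/2,1/r\}$. For $E>0$, let $\RR_{N,E}$ be the form \eqref{form} on $\SN$ built from the measures $\beta_{\sqrt E r}$. Let $G_{N,E}$ be its spectral gap.
\end{defi}

Thus $\RR_{N,E}$ describes the reference walk at energy $E$ per particle, rescaled to $\SN$. It is a bounded form on $L^2(\sigma)$, and its collisions change each velocity by at most $E^{-1/2}$. By \eqref{leg}, its multipliers are within absolute constants of
\begin{equation}\label{mult}
\min\Big\{Er^2,\ 1,\ \frac{\ell^2}{Er^2}\Big\}\ .
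\end{equation}

\begin{lm}\label{compare}
Assume \eqref{hyp}, and let $R\ge1$. For all $0<r\le R$ and $\ell\ge1$,
\[
a_\ell(r)\ge c\,\nu_*(R)\min\{r^2,1,\ell^2/r^2\}\ .
\]
Hence $\E_N(f)\ge c\,\nu_*(R)\RR_{N,1}(f)$ if all relative speeds are at most $R$ on the support of $f$.
\end{lm}

\begin{proof}
For $r\ge1$, use \eqref{leg} and
\[
\min\{1,\ell^2\sin^2\theta\}\ge\min\{1,r^2\sin^2\theta\}\,\min\{1,\ell^2/r^2\}
\]
to get $a_\ell(r)\ge c\,\nu(r)\min\{1,\ell^2/r^2\}$. For $r\le1$, \eqref{leg} gives $a_\ell(r)\ge c\,\nu(r)/r^2\ge cr^2$, while $\nu_*(R)\le\nu(1)\le A$. The last assertion follows because collisions preserve $r$.
\end{proof}

The lower bounds in this paper all use the following theorem, which is proved in Section~\ref{sec:low}.

\begin{thm}\label{ref}
Let $\tau(E)=E/(1+E)^2$. There is an absolute constant $c>0$ such that $G_{N,E}\ge c\,\tau(E)$ for all $N\ge2$ and $E>0$.
\end{thm}

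Only $E=1$ is needed for the applications, but the induction passes through other energies. We set
\[
\delta_N=\inf_{E>0}\frac{G_{N,E}}{\tau(E)}\ .
\]

\begin{lm}\label{start}
For each $N\ge2$, $\delta_N>0$.
\end{lm}

\begin{proof}
On $\SN$ we have $r^2\le2N$. Hence \eqref{mult} is at least
\[
\frac{Er^2}{(1+Er^2)^2}\ge(2N)^{-2}\tau(E)\,r^2\ .
\]
Now apply Theorem~\ref{quoted}(c).
\end{proof}

\subsection{Conditioning on one velocity}

Let $P_k$ be the conditional expectation given $v_k$. Given $v_k$, the other velocities can be written as
\begin{equation}\label{slice}
v_j=-\frac{v_k}{N-1}+\sqrt{w_k}\,y_j\ ,\qquad w_k=1+\frac{N-1-Nx_k}{(N-1)^2}\ ,
\end{equation}
with $y$ uniform on $\mathcal S_{N-1}$. Define the set of configurations with a very fast particle,
\[
\mathcal B_N=\{v\ :\ \max_kx_k>N^{3/4}\}\ .
\]

\begin{lm}\label{rec}
Let $N\ge3$ and $E>0$, and let $f$ have mean zero and norm one. Then
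\[
\RR_{N,E}(f)\ge\delta_{N-1}\,\tau(E)\Big(1-\frac{C}{N^{5/4}}-\frac CN\int_{\mathcal B_N}f^2\dd\sigma\Big)\ .
\]
\end{lm}

\begin{proof}
Each pair avoids $N-2$ values of $k$. In the variables $y$, the pairs avoiding $k$ collide as in $\RR_{N-1,Ew_k}$. Applying the definition of $\delta_{N-1}$ on each slice gives
\begin{equation}\label{rec1}
\RR_{N,E}(f)\ge\frac{\delta_{N-1}}{N-1}\sum_k\int\tau(Ew_k)(f-P_kf)^2\dd\sigma\ .
\end{equation}
Put $d_k=w_k-1$ and $t=E/(1+E)$. Since $(1+a)^{-2}\ge1-2a$ for $a>-1$,
\[
\frac{\tau(Ew_k)}{\tau(E)}=\frac{1+d_k}{(1+td_k)^2}\ \ge\ 1+(1-2t)d_k-2td_k^2=:m_k\ .
\]
As $m_k$ depends only on $v_k$, the sum in \eqref{rec1} is at least $\tau(E)(I_1-I_2)$, where
\[
I_1=\int\Big(\sum_km_k\Big)f^2\dd\sigma\ ,\qquad I_2=\sum_k\int m_k(P_kf)^2\dd\sigma\ .
\]

We have $|d_k|\le C(1+x_k)/N$, and conservation of energy gives $\sum_kd_k=-N/(N-1)^2$. Since $\sum_kx_k^2\le N\max_kx_k$ and $1\le\max_kx_k\le N$,
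\[
\sum_km_k\ge N-\frac CN\max_kx_k\ge N-CN^{-1/4}-C\one_{\mathcal B_N}\ .
\]
Next,
\[
m_k\le1+CN^{-1/4}+\frac{Cx_k}{N}\one_{\{x_k>N^{3/4}\}}\ .
\]
For the first two terms we use Theorem~\ref{quoted}(a). For the third we use $(P_kf)^2\le P_k(f^2)$ and $\sum_kx_k=N$. This yields
\[
I_2\le1+CN^{-1/4}+C\int_{\mathcal B_N}f^2\dd\sigma\ .
\]
Thus $I_1-I_2\ge N-1-CN^{-1/4}-C\int_{\mathcal B_N}f^2\dd\sigma$, and we insert this in \eqref{rec1}.
\end{proof}

For an arbitrary $f$, Lemma~\ref{rec} loses a factor $1-C/N$ at each step. That leads only to a gap bounded below by a negative power of $N$. We must show that the functions which determine a small gap have little mass on $\mathcal B_N$.

\section{Lower bound on $\Delta_N$}\label{sec:low}

\subsection{Slowing down the fast particles}

As in the heuristic discussion in \cite[Section 3]{CCL14}, we detect fast particles by the fourth moment
\[
Y(v)=\sum_kx_k^2\ .
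\]
For $q\ge12$, consider the form in which every kick has size exactly $q$:
\[
\Q_q(g)=\frac1{N-1}\sum_{i<j}\int_{\{r\ge2q\}}\big\langle(g(v')-g(v))^2\big\rangle_\theta\dd\sigma\ ,\qquad \sin\frac\theta2=\frac qr\ .
\]
By \eqref{leg}, its multipliers are at most $2\min\{1,q^2\ell^2/r^2\}\one_{\{r\ge2q\}}$.

For $r\ge1$, the quantity \eqref{mult} is at least $\min\{E,1/E\}\min\{1,\ell^2/r^2\}$. For $r\ge q$ and $E\le q^{-2}$, it is at least $Eq^2\min\{1,q^2\ell^2/r^2\}$. Since $\tau(E)\le\min\{E,1/E\}$, we obtain
\begin{align}
\tau(E)\,\Q_{12}&\le C\,\RR_{N,E}&&\text{for all }E\ ,\label{c1}\\
q^2\,\tau(E)\,\Q_q&\le C\,\RR_{N,E}&&\text{for }E\le q^{-2}\ ,\label{c2}
\end{align}
with $C$ independent of $q$.

The next inequality plays the role of a Lyapunov condition, as in \cite{BBCG}. A fast particle that kicks a slow one loses energy, and at least half of the particles are slow. The reverse collision needs a partner with speed of order $q$, and conservation of energy allows only a few of those.

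\begin{lm}\label{hardy}
For all $N\geq 2$, $q\ge12$ and $g\in L^2(\sigma)$,
\[
\int_{\{Y\ge200q^2N\}}g^2\dd\sigma\le8\,\Q_q(g)+\frac{64}{q^2}\,\|g\|^2\ .
\]
\end{lm}

\begin{proof}
Let $\pi_k=x_k^2/Y$, so that $\sum_k\pi_k=1$. Let $B_{kj}$ be the event that $x_k\ge100q^2$ and $x_j\le2$.

At least $N/2$ indices $j$ have $x_j\le2$. The indices with $x_k<100q^2$ contribute at most $100q^2N$ to $Y$. Therefore
\begin{equation}\label{out}
\sum_{k\ne j}\pi_k\one_{B_{kj}}\ge\frac N4\qquad\text{on }\{Y\ge200q^2N\}\ .
\end{equation}

Let $v\in B_{kj}$, so that $r\ge2q$, and let $v'$ result from a kick of size $q$ between $k$ and $j$. Then $q/2\le|v_j'|\le2q$. Since $x_k'+x_j'=x_k+x_j$, it follows that
\[
x_j\le x_j'\le x_k'\le x_k\qquad\text{and}\qquad x_k'\ge x_k-4q^2\ge0.96\,x_k\ .
\]
The first chain gives $Y(v')\le Y(v)$, and then the second gives $\pi_k(v)\le2\pi_k(v')$.

Now use $g(v)^2\le2(g(v')-g(v))^2+2g(v')^2$, average over $v'$, and apply reversibility to the last term:
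\[
\int_{B_{kj}}\pi_kg^2\dd\sigma\le2\int_{B_{kj}}\big\langle(g(v')-g(v))^2\big\rangle_\theta\dd\sigma+4\int_{\{x_j\ge q^2/4\}}\pi_kg^2\dd\sigma\ .
\]
Sum over $k\ne j$. The events $B_{kj}$ and $B_{jk}$ are disjoint, so the first terms add up to at most $2N\Q_q(g)$. At most $4N/q^2$ indices have $x_j\ge q^2/4$, so the second terms add up to at most $16Nq^{-2}\|g\|^2$. Together with \eqref{out}, this proves the lemma.
\end{proof}

Take $q=12$, for which $64/q^2<1/2$, and put $Y_0=200\cdot12^2N$. By \eqref{c1}, there is an absolute constant $C_1$ such that
\begin{equation}\label{dirichlet}
\tau(E)\|g\|^2\le C_1\RR_{N,E}(g)\qquad\text{whenever } g=0\text{ on }\{Y<Y_0\}\ .
\end{equation}

\subsection{Localization of the trial function}

Let $H$ be the bounded self-adjoint operator of the form $\RR_{N,E}$, and let $c_0=1/(2C_1)$.

\begin{lm}\label{local}
There is an absolute $N_0$ such that the following holds for all $N\ge N_0$ and $E>0$. Suppose that $G_{N,E}\le c_0\tau(E)$, and that
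\[
\|f\|=1\ ,\qquad\|(H-G_{N,E})f\|\le\tau(E)/N\ .
\]
Then $\int_{\mathcal B_N}f^2\dd\sigma\le CN^{-1/4}$.
\end{lm}

\begin{proof}
Note that $Y>N^{3/2}$ on $\mathcal B_N$.

Suppose first that $E\le N^{-1/4}$, and take $q=N^{1/8}$. For large $N$ we have $q\ge12$ and $\mathcal B_N\subset\{Y\ge200q^2N\}$. Since $\RR_{N,E}(f)\le(c_0+1)\tau(E)$, the bound \eqref{c2} gives $\Q_q(f)\le Cq^{-2}$. Lemma~\ref{hardy} then gives the claim.

Now suppose that $E>N^{-1/4}$. Let
\[
Z=Y^{1/4}\ ,\qquad\chi=(Z-Y_0^{1/4})_+\ .
\]
A collision of the pair $i,j$ moves each velocity by at most $E^{-1/2}$, and both speeds remain at most $(x_i+x_j)^{1/2}$. Hence
\[
|Z(v')-Z(v)|\le\frac{|Y(v')-Y(v)|}{Z(v)^3}\le\frac{8\,(x_i+x_j)^{3/2}}{E^{1/2}\,Y(v)^{3/4}}\ .
\]
Let $J(v,{\rm d}v')$ be the jump kernel of $H$. Each pair jumps at rate at most $2/(N-1)$, so
\begin{equation}\label{carre}
\int(\chi(v')-\chi(v))^2J(v,{\rm d}v')\le\frac CE\,\frac{\sum_kx_k^3}{Y^{3/2}}\le\frac CE\ .
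\end{equation}
Expanding the squares gives the localization formula
\[
\RR_{N,E}(\chi f)=\int\chi^2f\,Hf\dd\sigma+\frac12\iint(\chi(v')-\chi(v))^2f(v)f(v')\,J(v,{\rm d}v')\dd\sigma\ .
\]
Since $\chi^2\le N$, the first term is at most $c_0\tau(E)\|\chi f\|^2+\tau(E)$. By reversibility and \eqref{carre}, the second is at most $C/E$.

On the other hand, \eqref{dirichlet} gives $\RR_{N,E}(\chi f)\ge2c_0\tau(E)\|\chi f\|^2$. Therefore
\[
\|\chi f\|^2\le C\Big(1+\frac1{E\tau(E)}\Big)\le C(1+E^{-2})\le CN^{1/2}\ .
\]
For large $N$ we have $\chi^2\ge N^{3/4}/4$ on $\mathcal B_N$, and the claim follows.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Theorem~\ref{ref}]
Let $N\ge N_0$, and let $E$ be such that $G_{N,E}\le c_0\tau(E)$. The number $G_{N,E}$ is the bottom of the spectrum of $H$ on functions of mean zero. So there are such functions $f$, of norm one, with $\|(H-G_{N,E})f\|$ arbitrarily small. Applying Lemmas~\ref{rec} and~\ref{local} to them gives
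\[
G_{N,E}\ge\delta_{N-1}\tau(E)(1-CN^{-5/4})\ .
\]
Including the remaining values of $E$, we have
\[
\delta_N\ge\min\big\{c_0,\ (1-CN^{-5/4})\,\delta_{N-1}\big\}\ .
\]
Increase $N_0$ so that $CN_0^{-5/4}<1$. Then for all $N\ge N_0$,
\[
\delta_N\ge\min\{c_0,\delta_{N_0}\}\prod_{n>N_0}(1-Cn^{-5/4})\ .
\]
The product is positive. Lemma~\ref{start} takes care of $\delta_2,\dots,\delta_{N_0}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Apply Lemma~\ref{compare} with $R=\sqrt{2N}$ and Theorem~\ref{ref} with $E=1$. By \eqref{hyp}, $\nu_*(\sqrt{2N})\ge A^{-1}\nu_*(\sqrt N)$.
\end{proof}

\section{Upper bound, and the linearized collision operator}\label{sec:up}

For $f=\sum_k\varphi(v_k)$, symmetry gives
\begin{equation}\label{add}
\E_N(f)=N\,\D_{12}\big(\varphi(v_1)+\varphi(v_2)\big)\ .
\end{equation}
Let $\varphi^\perp$ be the component of $\varphi$ orthogonal to $\mathcal I$ with respect to the law of $v_1$. The component in $\mathcal I$ adds only a constant to $f$. By Theorem~\ref{quoted}(b),
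\begin{equation}\label{var}
\Var f=N\big(1+O(1/N)\big)\|\varphi^\perp\|^2\ .
\end{equation}
If $\varphi$ vanishes for $|v|<R$, the Schwarz inequality and Lemma~\ref{marg}(b) show that its component in $\mathcal I$ has norm at most $C\|\varphi\|/R$. Thus, for $N\ge10$,
\begin{equation}\label{perp}
\|\varphi^\perp\|^2\ge(1-CR^{-2})\|\varphi\|^2\ .
\end{equation}
The same bound holds in $L^2(M)$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Let $R_0$ be a large absolute constant, and let $R_0\le R\le\sqrt N/2$. Take
\[
\varphi(v)=\big(1-\big||v|^2-R^2\big|\big)_+\ ,
\]
and let $\Sigma$ be its support. By Lemma~\ref{marg}(a), the density of $x_1$ varies by a bounded factor on $[R^2-1,R^2+1]$. With \eqref{var} and \eqref{perp}, this gives
\begin{equation}\label{den}
\Var f\ge cN\sigma(v_1\in\Sigma)\ .
\end{equation}

The function $\varphi(v_1)+\varphi(v_2)$ is even in $\omega$. So in \eqref{add} we may replace any $\theta>\pi/2$ by $\pi-\theta$, which does not change $\nu$. The kick $q=r\sin(\theta/2)$ is then at most $r\sin\theta$. Conservation of energy gives
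\[
|x_1'-x_1|=|x_2'-x_2|\le2|v_2|q+q^2\ ,
\]
and hence
\[
(\varphi(v_1')-\varphi(v_1))^2\le C(1+x_2)\min\{1,r^2\sin^2\theta\}\ .
\]
The left side vanishes unless $v_1$ or $v_1'$ lies in $\Sigma$. By reversibility, we may assume $v_1\in\Sigma$ at the cost of a factor $2$. For the diffusion, $|\nabla_\omega x_1|=r|\Pi v_2|\le r|v_2|$. Altogether,
\begin{equation}\label{num}
\E_N(f)\le CN\int_{\{v_1\in\Sigma\}}(1+x_2)\,\nu(r)\dd\sigma\ .
\end{equation}

Fix $v_1\in\Sigma$. By Lemma~\ref{marg}(c), the conditional density of $v_2$ is at most $Ce^{-cx_2}$. If $r\ge1$, both $r/R$ and $R/r$ are at most $C(1+|v_2|)$. Iterating \eqref{hyp} then gives $\nu(r)\le C(1+|v_2|)^C\nu(R)$.

If $r<1$, then $|v_2|\ge R-2$ and $\nu(r)\le Ar^{-2}$, which is integrable in $v_2$. This region contributes at most $Ce^{-cR^2}$ to the conditional expectation, while $\nu(R)\geq cR^{-C}$ by \eqref{hyp}.

Hence \eqref{num} is at most $CN\nu(R)\sigma(v_1\in\Sigma)$, and \eqref{den} gives $\Delta_N^{\rm sym}\le C\nu(R)$. By \eqref{hyp}, the infimum of $\nu$ over $[R_0,\sqrt N/2]$ is at most $C\nu_*(\sqrt N)$.

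For the finitely many $N<4R_0^2$, take $f=\sum_k(v_k\cdot e)^2$ with $e$ a unit vector. This function is symmetric and not constant, and $\E_N(f)\le C\int\nu(r)\dd\sigma\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lin}]
The estimates just made, with $M\otimes M$ in place of $\sigma$, give $\Lambda\le C\nu(R)$ for every $R\ge R_0$. This proves the upper bound.

For the lower bound we let $N\to\infty$ with additive trial functions, following \cite[Section 5]{CCL14}. Let $\varphi\in L^2(M)$, and apply Theorem~\ref{ref} with $E=1$ to $\sum_k\varphi(v_k)$. The reference law has bounded rates. So \eqref{add}, \eqref{var}, Lemma~\ref{marg}(b) and dominated convergence give
\[
\mathcal L_{\rm ref}(\varphi)\ge c\,\operatorname{dist}_{L^2(M)}(\varphi,\mathcal I)^2\ ,
\]
where $\mathcal L_{\rm ref}$ is the linearized form of the reference law. Under $M\otimes M$, too, $\omega$ is uniform given $z$ and $r$. The multiplier bound in Lemma~\ref{compare} therefore yields $\mathcal L\ge c\,(\inf_{r\ge1}\nu(r))\,\mathcal L_{\rm ref}$.
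\end{proof}

\section{The gap for Coulomb forces}\label{sec:cou}

In this section $\E_N$ is the form \eqref{BP}, so $\nu(r)=2/r$. For a pair $i,j$ write
\[
X=\Pi(\nabla_i-\nabla_j)=\frac2r\nabla_\omega\ ,\qquad X^2=\frac4{r^2}\Delta_\omega\ .
\]
Since $x_i-x_j=2r\,z\cdot\omega$ and $\Pi v_i=\Pi v_j$,
\begin{equation}\label{X}
Xx_i=-Xx_j=2\Pi v_j\ ,\qquad X^2x_j=\frac{4(x_i-x_j)}{r^2}\ .
\end{equation}
Put $s_k=|v_k|/\sqrt N$ and
\[
U(s)=\frac{3}{2s(1-s^2)}\ .
\]
On $(0,1)$, the minimum of $U$ is $\lambda:=9\sqrt3/4$, attained only at $s^2=1/3$. We shall see that holding a particle at speed $s\sqrt N$ costs $U(s)/\sqrt N$. The factor $1/s$ comes from the transfer rate. The factor $1/(1-s^2)$ comes from the cooling of the other particles.

\subsection{A sharp inequality for fast particles}

\begin{lm}\label{sharp}
Let $V$ be continuous on $[0,1]$ and zero near $0$, with $0\le V\le U$. There are numbers $\epsilon_N\to0$ such that for all Lipschitz $g$,
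\[
(1+\epsilon_N)\sqrt N\,\E_N(g)\ge\int\Big(\sum_kV(s_k)-\epsilon_N\Big)g^2\dd\sigma\ .
\]
\end{lm}

\begin{proof}
In this proof, constants and $o(1)$ terms may depend on $V$, but not on $v$ or $g$. Suppose $V=0$ on $[0,s_0]$. Let $\Theta(s)=sV(s)$, extended as a constant for $s>1$. Put $L=N^{1/10}$ and $\psi_j=e^{-x_j/L}$.

For a pair $k,j$ let
\[
h=-\tfrac12L\,\Theta(r/\sqrt N)\,(\psi_k+\psi_j)\ .
\]
Expand $|Xg+gXh|^2\ge0$ and integrate by parts in $\omega$. This gives
\begin{equation}\label{gs}
\int r^{-1}|Xg|^2\dd\sigma\ge\int W_{kj}\,g^2\dd\sigma\ ,\qquad W_{kj}=r^{-1}\big(X^2h-|Xh|^2\big)\ .
\end{equation}

We evaluate $W_{kj}$ at a point, with the labels chosen so that $x_k\ge x_j$. It vanishes unless $r\ge s_0\sqrt N$, which forces $s_k\ge s_0/2$. At most $4/s_0^2$ indices $k$ have this property. For them, all terms containing $\psi_k$ are smaller than any power of $1/N$. So are all terms containing $\psi_j$, unless $x_j\le\sqrt N$. Up to such errors, \eqref{X} gives
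\[
rW_{kj}=2\Theta\psi_j\Big(\frac{x_k-x_j}{r^2}-\frac{|\Pi v_j|^2}{L}\Big)-\Theta^2\psi_j^2|\Pi v_j|^2\ ,
\]
with $\Theta$ evaluated at $r/\sqrt N$.

Let $e_k=v_k/|v_k|$. When $s_k\ge s_0/2$ and $x_j\le\sqrt N$, we have
\[
r/\sqrt N=s_k+o(1)\ ,\qquad \omega=e_k+o(1)\ ,\qquad (x_k-x_j)/r^2=1+o(1)\ .
\]
Since $\psi_j^2\le\psi_j$, it follows that
\[
\sqrt N\,W_{kj}\ge\frac{\psi_j}{s_k}\Big[2\Theta(s_k)-\Theta(s_k)^2\big(x_j-(v_j\cdot e_k)^2\big)\Big]-o(1)(1+x_j)\ .
\]

Define the traceless quadratic form $D_k$ and the anisotropy $\alpha_k$ by
\[
D_k(u)=(u\cdot e_k)^2-\tfrac13|u|^2\ ,\qquad\alpha_k=\frac1N\sum_{j\ne k}\psi_jD_k(v_j)\ .
\]
Since $1-\psi_j\le x_j/L$, we have $N^{-1}\sum_{j\ne k}\psi_j=1-o(1)$. Also,
\[
\frac1N\sum_{j\ne k}\psi_j\big(x_j-(v_j\cdot e_k)^2\big)\le\frac23(1-s_k^2)-\alpha_k\ .
\]
The hypothesis $V\le U$ says that $\frac23(1-s^2)\Theta(s)\le1$. Summing \eqref{gs} over all pairs, we therefore find
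\begin{equation}\label{almost}
\sqrt N\,\E_N(g)\ge\int\Big(\sum_kV(s_k)+\sum_ks_kV(s_k)^2\alpha_k-o(1)\Big)g^2\dd\sigma\ .
\end{equation}

It remains to remove the anisotropy, using the collisions among the other particles. With all sums omitting the index $k$,
\[
\sum_{i<j}\psi_i\psi_jD_k(v_i-v_j)=\Big(\sum_j\psi_j\Big)\sum_j\psi_jD_k(v_j)-D_k\Big(\sum_j\psi_jv_j\Big)\ .
\]
The total momentum is zero and $1-\psi_j\le|v_j|/\sqrt L$, so $N^{-1}\sum_{j\neq k}\psi_jv_j=o(1)$. Hence
\[
\alpha_k=\frac1{N^2}\sum_{i<j;\ i,j\ne k}\psi_i\psi_j\,r^2D_k(\omega)+o(1)\ ,
\]
where $r$ and $\omega$ now belong to the pair $i,j$.

Neither $\psi_i\psi_j$ nor $v_k$ depends on this $\omega$, and $D_k(\omega)=-\frac16\Delta_\omega D_k(\omega)$. We integrate by parts in $\omega$, and use the bounds $\sum_ks_kV(s_k)^2\le C$ and $r^{7/2}\psi_i\psi_j\le CL^{7/4}$. Up to $o(1)\|g\|^2$, the anisotropy term in \eqref{almost} is then at most
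\[
\frac{CL^{7/4}}{N^2}\sum_{i<j}\int|g|\,r^{-1/2}|Xg|\dd\sigma\le CL^{7/4}N^{-3/4}\,\|g\|\,\big(\sqrt N\E_N(g)\big)^{1/2}
\]
in absolute value. This is $o(1)\big(\|g\|^2+\sqrt N\E_N(g)\big)$, which completes the proof.
\end{proof}

\subsection{The structure of the slowest mode}

\begin{proof}[Proof of Theorem~\ref{coulomb}]
We begin with the lower bound. Let $f$ be Lipschitz with mean zero and norm one, and fix a small $\eta>0$. Choose smooth functions $\chi_0,\chi_1\ge0$ of $Y/N^2$ such that
\[
\chi_0^2+\chi_1^2=1\ ,\qquad\chi_0=1\text{ if }Y\le\eta^4N^2\ ,\qquad\chi_0=0\text{ if }Y\ge2\eta^4N^2\ .
\]
By \eqref{X}, $XY=4(x_i-x_j)\Pi v_j$. Since $|x_i-x_j|\le r(|v_i|+|v_j|)$,
\[
r^{-1}|XY|^2\le16(|v_i|+|v_j|)^3\min\{x_i,x_j\}\le C\sqrt N\,x_ix_j\ .
\]
The IMS localization formula \cite{CFKS} is the identity
\[
\sum_{a=0,1}|X(\chi_af)|^2=|Xf|^2+f^2\sum_{a=0,1}|X\chi_a|^2\ .
\]
Together with the preceding bound, it gives
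\[
\E_N(f)\ge\E_N(\chi_0f)+\E_N(\chi_1f)-C_\eta N^{-5/2}\ .
\]

On the support of $\chi_0$, every $s_k$ is at most $2\eta$. Lemma~\ref{compare} with $R=4\eta\sqrt N$ and Theorem~\ref{ref} give
\[
\sqrt N\,\E_N(\chi_0f)\ge\frac c\eta\Var(\chi_0f)\ .
\]
The mean of $\chi_0f$ equals that of $(\chi_0-1)f$. It tends to zero by the Schwarz and Markov inequalities, because $\int Y\dd\sigma\le CN$. We take $\eta$ so small that $c/\eta\ge2\lambda$, and that $U\ge2\lambda$ on $(0,2\eta]$.

On the support of $\chi_1$, some $s_k$ is at least $\eta^2$, because $Y\le N\max_kx_k$. Apply Lemma~\ref{sharp} to $\chi_1f$, with a function $V$ that equals $\min\{U,2\lambda\}$ on $[\eta^2,1]$. We obtain
\begin{equation}\label{final}
(1+o(1))\sqrt N\,\E_N(f)\ge\int\Big[2\lambda\chi_0^2+\chi_1^2\sum_kV(s_k)\Big]f^2\dd\sigma-o(1)\ .
\end{equation}
The bracket is at least $\lambda$ everywhere. Hence $\liminf\sqrt N\Delta_N\ge\lambda$.

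In fact the bracket is at least $2\lambda$, unless $\chi_1=1$ and exactly one $s_k$ is at least $\eta^2$. In that case it is at least $\min\{U(s_k),2\lambda\}$. Since $U$ has a unique minimum and $\eta$ is arbitrarily small, \eqref{final} also proves the statement about $f_N$.

For the upper bound, let $\rho_N$ be the density of $x_1$. Let $\zeta\ne0$ be smooth and supported in a small neighborhood of $1/3$. Take
\[
f=\sum_k\phi(x_k)\ ,\qquad\phi(x)=\zeta(x/N)\,\rho_N(x)^{-1/2}\ .
\]
By \eqref{var} and \eqref{perp}, $\Var f=(1+o(1))N^2\int\zeta(t)^2\dd t$.

The cross term in $|X\phi(x_1)+X\phi(x_2)|^2$ occurs only if both $x_1$ and $x_2$ exceed $N/4$. So by \eqref{X} and symmetry,
\[
\E_N(f)\le4N\int\phi'(x_1)^2\,\frac{|\Pi v_2|^2}{r}\,\big(1+\one_{\{x_2>N/4\}}\big)\dd\sigma\ .
\]
Condition on $v_1$, with $x_1=tN$ and $t$ in the support of $\zeta$. By Lemma~\ref{marg}(c), the region $x_2>\sqrt N$ contributes less than any power of $1/N$ to the conditional expectation of the last two factors. Elsewhere $r=(1+o(1))\sqrt{tN}$ and $\omega=v_1/|v_1|+o(1)$. By \eqref{slice}, this conditional expectation is therefore
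\[
(1+o(1))\,\frac{2(1-t)}{3\sqrt{tN}}\ .
\]
By Lemma~\ref{marg}(a), uniformly in $t$,
\[
\phi'(tN)\,\rho_N(tN)^{1/2}=\frac{3\,\zeta(t)}{4(1-t)}+o(1)\ .
\]
Combining these,
\[
\limsup_{N\to\infty}\sqrt N\,\Delta_N^{\rm sym}\le\frac{\int U(\sqrt t)\,\zeta(t)^2\dd t}{\int\zeta(t)^2\dd t}\ .
\]
The right side tends to $\lambda$ as the support of $\zeta$ shrinks to $1/3$.
\end{proof}

\section{Estimates on the sphere}\label{sec:sph}

The following results are due to Carlen, Carvalho, Geronimo and Loss. Part (a) is the case $\alpha=0$ of \cite[Theorem 1.4]{CCL20}. Part (b) comes from the spectrum of the pair correlation operator, computed in \cite{CGL}; see also \cite[Section 2]{CCL20}. Part (c) is contained in \cite[Theorem 1.2]{CCL20}, with $\alpha=2$ and $b=1$. Theorem numbers refer to the arXiv version.

\begin{thm}\label{quoted}
\leavevmode
\begin{enumerate}
\item[(a)] If $N\ge3$ and $f\in L^2(\sigma)$ has mean zero, then
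\[
\sum_k\|P_kf\|^2\le(1+CN^{-1/2})\|f\|^2\ .
\]
\item[(b)] If $N\ge3$ and $\varphi(v_1)$ is orthogonal in $L^2(\sigma)$ to $1$, $|v_1|^2$ and the components of $v_1$, then
\[
\Big|\int\varphi(v_1)\varphi(v_2)\dd\sigma\Big|\le CN^{-2}\|\varphi(v_1)\|^2\ .
\]
\item[(c)] For each $N\ge2$, the form \eqref{form} with multipliers $a_\ell(r)=r^2$, $\ell\geq1$, has a positive spectral gap.
\end{enumerate}
\end{thm}

We also use the standard formulas for the marginals of $\sigma$.

\begin{lm}\label{marg}
Let $N\ge10$.
\begin{enumerate}
\item[(a)] The density of $x_1$ is proportional to $x^{1/2}\big(1-\frac{x}{N-1}\big)_+^{(3N-8)/2}$.
\item[(b)] The densities of $v_1$ and of $(v_1,v_2)$ are at most $CM$ and $CM\otimes M$. They converge pointwise to $M$ and $M\otimes M$.
\item[(c)] Given $v_1$ with $x_1\le N/2$, the density of $v_2$ is at most $Ce^{-cx_2}$.
\end{enumerate}
\end{lm}

\begin{proof}
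The set $\SN$ is a round sphere in a space of dimension $3N-3$. For $m=1,2$, the density of $(v_1,\dots,v_m)$ is therefore proportional to
\[
\Big(1-\frac1N\sum_{k\le m}x_k-\frac{|v_1+\dots+v_m|^2}{N(N-m)}\Big)_+^{(3N-3m-5)/2}\ .
\]
This gives (a). The displayed function tends to $\exp(-\frac32\sum_{k\le m}x_k)$. It is bounded by a constant times this limit, because $1-a\le e^{-a}$ and $\sum_kx_k\le N$. This gives (b).

For (c), use \eqref{slice}, where now $1/3\le w_1\le2$ and $|v_1|/(N-1)\le1$, together with the same Gaussian bound on $\mathcal S_{N-1}$.
\end{proof}

\begin{lm}\label{legendre}
The bounds \eqref{leg} hold for all $\ell\ge1$ and $0\le\theta\le\pi$.
\end{lm}

\begin{proof}
The upper bound follows from $|\mathsf P_\ell|\le1$ and $|\mathsf P_\ell'|\le\ell(\ell+1)/2$ on $[-1,1]$.

If $\ell\sin\theta\ge1$, the lower bound follows from Bernstein's inequality \cite[Theorem 7.3.3]{Sz},
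\[
|\mathsf P_\ell(\cos\theta)|\le\Big(\frac{2}{\pi\ell\sin\theta}\Big)^{1/2}\ .
\]

Suppose that $\ell\sin\theta<1$ and $\theta\le\pi/2$, so that $\ell\theta\le\pi/2$. We have $\mathsf P_\ell(\cos\theta)=\sum_{m=0}^\ell c_m\cos m\theta$ with $c_m\ge0$; see \cite[Section 4.9]{Sz}. Expanding at $\theta=0$ gives $\sum c_m=1$ and $\sum m^2c_m=\ell(\ell+1)/2$. Since $0\le\cos a\le1-2a^2/\pi^2$ for $|a|\le\pi/2$,
\[
0\le\mathsf P_\ell(\cos\theta)\le1-\ell^2\theta^2/\pi^2\ .
\]
The case $\theta>\pi/2$ follows because $|\mathsf P_\ell|$ is even.
\end{proof}

\end{document}
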